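\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diff}{diff}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}

\begin{document}

\title{The Smale Conjecture for Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Preface}

The Smale Conjecture says that a compact group of symmetries carries the whole homotopy type of an infinite-dimensional group of automorphisms. For diffeomorphisms of elliptic $3$-manifolds it is now a theorem. Hatcher \cite{Ha} proved it for $S^3$. Hong, Kalliongis, McCullough and Rubinstein \cite{HKMR}, extending work of Ivanov, proved it for lens spaces other than $\mathbb{RP}^3$ and for the manifolds containing incompressible Klein bottles. Bamler and Kleiner \cite{BK1,BK2} proved it in general.

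There is a contact version as well. Eliashberg and Mishachev \cite{EM} showed that $\U(2)$ is homotopy equivalent to the group of contactomorphisms of the standard $3$-sphere. It is natural to ask whether the same holds for $\U(n)$ acting on $S^{2n-1}$, or for any contact manifold of higher dimension. We show that it never does. Our main results are these:
\begin{enumerate}
\item[1.] For every closed contact manifold of dimension at least $5$, the identity component of the contactomorphism group is not homotopy equivalent to any finite-dimensional complex (Theorem~\ref{thm:main}).
\item[2.] For every closed contact manifold of dimension at least $7$, the third homotopy group of the contactomorphism group has an element of infinite order, supported in a Darboux ball (Theorem~\ref{thm:pi3}).
\end{enumerate}

The resulting picture is as follows.
\medskip

\begin{center}
\renewcommand{\arraystretch}{1.3}
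\begin{tabular}{|l|l|}
\hline
contact manifold & contact Smale Conjecture\\
\hline\hline
standard $S^3$ & true \cite{EM}\\
\hline
standard $S^{2n-1}$ and its quotients, $n\geq 3$ & false (Corollary~\ref{cor:smale})\\
\hline
any closed one of dimension $\geq 5$ & false (Corollary~\ref{cor:smale})\\
\hline
\end{tabular}
\end{center}
\medskip

Section~\ref{sec:outline} gives an overview of the argument. The only substantial input from contact topology is the $h$-cobordism theorem for flexible Weinstein structures, which is used without parameters.

\section{Contact manifolds and the Smale Conjecture}\label{sec:intro}

Contact structures are cooriented, so contact manifolds are oriented. We write $\Cont(M)$ for the group of coorientation-preserving contactomorphisms of $M$, with the $C^\infty$-topology. As in \cite{HKMR}, a lower-case name such as $\cont(M)$ or $\diff(M)$ means the path component of the identity.

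\begin{theorem}\label{thm:main}
Let $M$ be a closed contact manifold of dimension at least $5$. For every $N$ there are a prime $p$ and a degree $i>N$ with $H_i(\cont(M);\F_p)\neq 0$. In particular, $\cont(M)$ is not weakly homotopy equivalent to a finite-dimensional CW-complex.
\end{theorem}

\begin{corollary}\label{cor:smale}
For $M$ as in Theorem~\ref{thm:main}, no homomorphism from a finite-dimensional Lie group to $\Cont(M)$ is a homotopy equivalence, even on identity components. The inclusion $\U(n)\to\Cont(S^{2n-1})$ is a homotopy equivalence if and only if $n\leq 2$.
\end{corollary}

\noindent Here the case $n=1$ is elementary and the case $n=2$ is \cite{EM}. In dimensions above $5$ we can also exhibit a specific homotopy class.

\begin{theorem}\label{thm:pi3}
Let $M$ be a closed contact manifold of dimension at least $7$. There is an element of $\pi_3(\cont(M))$, supported in a Darboux ball, whose image in $\pi_3(\diff(M))$ has infinite order.
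\end{theorem}

\noindent We do not know whether Theorem~\ref{thm:pi3} holds in dimension $5$.

Section~1.4 of \cite{HKMR} explains how a flow on the space of metrics would imply the Smale Conjecture. Corollary~\ref{cor:smale} rules out the contact analogue of such a flow. The pairs consisting of a contact form for the standard structure on $S^{2n-1}$ and a compatible complex structure on its kernel form a contractible space. The pairs isomorphic to the round one form the orbit $\Cont(S^{2n-1})/\U(n)$. For $n\geq 3$ this orbit is not contractible, so it is not a retract.

We now describe the earlier work on which this paper draws. Casals and Sp\'a\v{c}il \cite{CS} studied the classes in contactomorphism groups that come from $\U(n)$. Casals, Keating and Smith \cite{CKS} obtained exotic families in the overtwisted setting. Eliashberg and Kragh have announced applications of spaces of $h$-cobordisms to spaces of Legendrians and contactomorphisms, and higher torsion of Legendrians is developed in \cite{AIS}. The use of flexible Weinstein structures on nontrivial $h$-cobordisms is due to Courte \cite{Co}.

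On the smooth side, Antonelli, Burghelea and Kahn \cite{ABK} first showed that certain diffeomorphism groups do not have finite homotopy type. Our Section~\ref{sec:last} is in the spirit of Hubbuck's torus theorem \cite{Hu}. The class in Theorem~\ref{thm:pi3} is a contact version of the first Farrell--Hsiang class \cite{FH}, and we detect it by the higher torsion of Igusa and Klein \cite{I1,I2}. Lemma~\ref{lem:circle} is a counterpart of Bunke's formula for analytic torsion \cite{Bu}. The idea of testing characteristic classes on fake lens spaces at large primes comes from Galatius and Randal-Williams \cite{GRW}. The varieties of Section~\ref{sec:X} are due to Koras and Russell \cite{KR}. Casals and Murphy \cite{CM} showed that the simplest of them is Stein deformation equivalent to $\C^3$. That result suggested the construction, though we do not use it.

\section{Outline of the proof}\label{sec:outline}

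Throughout, $n\geq 3$ and $d=2n-1$. The cyclic subgroup of order $m$ in $S^1$ is $C_m$, and $u$ is the generator of $H^2(\CP^2)$.

Section~\ref{sec:torsion} recalls the torsion class $\tau(E)\in H^4(B;\R)$ of a smooth bundle $E\to B$. It has two useful features. It is local, so a ball bundle with nonzero torsion remains nontrivial after it is implanted in any manifold. And for a bundle that comes from a circle action, it can be read off from the orbit types.

In Section~\ref{sec:X} we obtain circle actions on $S^d$ from contractible affine varieties. Each action is equivariantly $h$-cobordant to a linear one, but has different torsion.

To implant a contact sphere bundle in $M$, we need a section along which the contact planes are trivialized. This forces two Chern classes to vanish, which does not happen for the circle actions themselves. In Section~\ref{sec:contact} we restrict to a subgroup $C_p$, choosing the weights so that both classes vanish mod~$p$. The subgroup acts freely, so a flexible Weinstein structure on the quotient $h$-cobordism makes it act by contactomorphisms of the standard sphere. This gives a contact ball bundle over a punctured lens space, and Section~\ref{sec:modp} shows that its torsion survives mod~$p$ in $M$.

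In Section~\ref{sec:last} we implant $2(p-1)$ copies of this bundle in disjoint balls. If $\cont(M)$ were finite-dimensional, the resulting family would contradict the relation $P^1P^1t=2t^p$ for the torsion class $t$. Section~\ref{sec:pi3} proves Theorem~\ref{thm:pi3}.

\section{Higher torsion and circle actions}\label{sec:torsion}

Put $\Lambda=\Z[1/6]$. In the next statement, bundles are smooth, their fibers are compact and oriented, and the fundamental group of the base acts trivially on the rational homology of the fiber. The fiberwise double of $E$ is $DE$.

\begin{theorem}[\cite{I1,I2,BDKW}]\label{thm:torsion}
Bundles $E\to B$ with closed fiber have a natural class $\tau(E)=\tau_B(E)\in H^4(B;\R)$ with the following properties.
\begin{enumerate}
\item[(T1)] If $E$ is the union of bundles $E_1$ and $E_2$ along their common fiberwise boundary, then $\tau(E)=\frac12\tau(DE_1)+\frac12\tau(DE_2)$.
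\item[(T2)] If $E'\to E$ is an oriented linear $S^k$-bundle, then
\[\tau_B(E')=\chi(S^k)\,\tau_B(E)+\operatorname{tr}(\tau_E(E')).\]
Here $\operatorname{tr}$ multiplies by the Euler class of the vertical tangent bundle of $E$ and then integrates over the fiber.
\item[(T3)] There is a constant $\kappa\neq0$ such that an oriented circle bundle with Euler class $e$ has torsion $\kappa e^2$.
\item[(T4)] The values of $\tau(E)$ on $H_4(B;\Z)$ lie in $\Lambda$. In particular, $\kappa\in\Lambda$.
\end{enumerate}
\end{theorem}

Properties (T1) and (T2) are Igusa's axioms. They hold, along with (T3), for the Igusa--Klein torsion \cite{I2}. Property (T4) is achieved by rescaling, for the following reason. By \cite{BDKW}, $\tau$ is proportional to the smooth torsion of \cite{DWW}. The latter is the pullback of a fixed real class along a map from $B$ to a component of the infinite loop space $\operatorname{hofib}(Q(S^0)\to K(\Q))$. By the theorems of Borel \cite{Bo2} and Quillen \cite{Qu}, the groups $\pi_1$, $\pi_2$, $\pi_3$ of this space are torsion, and $\pi_4$ is infinite cyclic modulo torsion. Stable $k$-invariants in this range vanish once $6$ is inverted. So the fourth homology of the component, with coefficients in $\Lambda$, is $\Lambda$ modulo torsion, and a real multiple of the fixed class takes values in $\Lambda$.

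For a manifold $Z$ with a circle action, let $E(Z)$ be the bundle $S^5\times_{S^1}Z\to\CP^2$. Suppose that the action has no fixed points, and let $Z_{(m)}$ be the set of points whose stabilizer is exactly $C_m$. Define
\[\eps(Z)=\sum_{m\geq1} m^2\,\chi_c(Z_{(m)}/S^1),\]
where $\chi_c$ is the Euler characteristic with compact supports. We use the same definition for semialgebraic sets. The number $\eps$ is additive over decompositions into invariant pieces, and $\eps(Z\times\R)=-\eps(Z)$. Moreover:
\begin{equation}\label{eq:torus}
\parbox{0.85\textwidth}{If the action extends to a $2$-torus action with finite stabilizers, then $\eps(Z)=0$.}
\end{equation}
Indeed, each $Z_{(m)}/S^1$ then has a circle action without fixed points.

\begin{lemma}\label{lem:circle}
Let $Z$ be a closed oriented manifold of odd dimension, with a circle action that has no fixed points. Assume that the normal bundle of each fixed set $Z^{C_m}$ has an invariant complex structure. Then $\tau(E(Z))=\kappa\,\eps(Z)\,u^2$.
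\end{lemma}

\begin{proof}
We induct on the number of different stabilizers, and may assume that $Z$ is connected.

Suppose that every stabilizer is $C_m$, and put $Q=Z/S^1$. Then $E(Z)$ is a circle bundle over $\CP^2\times Q$ with Euler class $\pm mu+e$, for some $e\in H^2(Q)$. By (T2) and (T3), its torsion is $\kappa\operatorname{tr}((\pm mu+e)^2)=\kappa\,\chi(Q)\,m^2u^2$, as required.

Otherwise, let $C_m$ be a maximal stabilizer and $F$ its fixed set. This is an oriented manifold of odd dimension, to which the first case applies. Let $N$ be an invariant tubular neighborhood of $F$, and $Z'$ the closure of its complement. The double $DN$ is a linear bundle of even-dimensional spheres over $F$. The transfer for $E(F)$ vanishes because $F$ has odd dimension, so (T2) gives $\tau(E(DN))=2\kappa\,\eps(F)\,u^2$.

Scalar multiplication in the normal bundle and \eqref{eq:torus} show that $\eps(\partial N)=0$. Therefore $\eps(DN)=2\eps(F)$, and the lemma holds for $DN$. It holds for $DZ'$ by induction. Additivity gives $\eps(Z)=\frac12\eps(DN)+\frac12\eps(DZ')$, so (T1) completes the proof.
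\end{proof}

\section{The manifolds $X(a,b,\ell)$}\label{sec:X}

Let $a,b\geq2$ be relatively prime, and let $\ell\geq1$. The Koras--Russell threefold $X=X(a,b,\ell)$ is the hypersurface in $\C^4$ defined by
\[x+x^{\ell+1}y+z_1^a+z_2^b=0.\]
It is smooth, since the derivatives with respect to $x$ and $y$ have no common zero. The next fact is well known \cite{KR}, and we include the short proof.

\begin{lemma}\label{lem:contractible}
$X$ is contractible.
\end{lemma}

\begin{proof}
Let $X_0$ be the divisor $x=0$. Solving for $y$ identifies $X-X_0$ with $\C^*\times\C^2$. Fix $\eta$ with $\eta^b=-1$. Then $(y,s)\mapsto(0,y,s^b,\eta s^a)$ is a homeomorphism from $\C^2$ to $X_0$.

The function $x$ has a simple zero at a generic point of $X_0$, so a meridian of $X_0$ generates $\pi_1(X-X_0)$. Hence $X$ is simply connected. Consider the exact sequence for cohomology with compact supports. The groups $H_c^j(X)$ vanish for $j<4$, and
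\[0\to H^4_c(X)\to\Z\to\Z\to H^5_c(X)\to0\]
is exact. Since $H^5_c(X)\cong H_1(X)=0$, the middle map is an isomorphism. By Poincar\'e duality, $X$ is acyclic.
\end{proof}

Put $X'=X\times\C^{n-3}$. Let the circle act on $(x,y,z_1,z_2)$ with weights $(ab,-\ell ab,b,a)$, and on $\C^{n-3}$ with any nonzero weights $w_4,\dots,w_n$. The only fixed point is the origin. The tangent space there is the representation $V$ with weights
\[w_1=a,\quad w_2=b,\quad w_3=-\ell ab,\quad w_4,\ \dots,\ w_n.\]

The squared distance to the origin has finitely many critical values on $X'$. Let $Y$ be a level set above all of them, and let $W$ be the region between $Y$ and a small invariant sphere $S(V)$ about the origin. The interior of $W$ is equivariantly diffeomorphic to $X'-\{0\}$. Now $Y$ bounds a contractible Stein domain of complex dimension at least $3$, so it is simply connected and $W$ is an $h$-cobordism. By Smale's theorem, $W$ is diffeomorphic to $S^d\times[0,1]$ if we ignore the action.

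\begin{proposition}\label{prop:torsionY}
We have $\tau(E(S(V)))=\kappa\,(\sum w_i^2)\,u^2$ and
\[\tau(E(Y))=\kappa\,\Big(\sum_{i=1}^n w_i^2+2(a^2-1)(b^2-1)\Big)u^2.\]
\end{proposition}

\begin{proof}
The action is holomorphic, so Lemma~\ref{lem:circle} applies, and it remains to compute $\eps$. If $Z$ has no fixed points and $V'$ is any complex representation, then \eqref{eq:torus} and additivity give $\eps(Z\times V')=\eps(Z)$. A copy of $\C^*$ with weight $w$ has $\eps=-w^2$. Decomposing $V-\{0\}$ according to the first nonzero coordinate, we obtain
\[\eps(S(V))=-\eps(V-\{0\})=\textstyle\sum w_i^2.\]

Next we decompose $X'$ as in Lemma~\ref{lem:contractible}. The part where $x\neq0$ is the product of $\C^*$, with weight $ab$, and a representation. The part where $x=0$ is equivariantly homeomorphic to the representation with weights $1,w_3,\dots,w_n$. Therefore
\[-\eps(X'-\{0\})=a^2b^2+1+\sum_{i\geq3}w_i^2=\sum_{i=1}^n w_i^2+(a^2-1)(b^2-1).\]

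Finally, each $W^{C_m}/S^1$ is a compact orientable orbifold of odd dimension. By rational Poincar\'e duality, the Euler characteristic of its boundary is $-2$ times $\chi_c$ of its interior. By M\"obius inversion, $\eps$ is a linear combination of these Euler characteristics of fixed sets. So $\eps(Y)+\eps(S(V))=-2\eps(X'-\{0\})$, which gives the formula.
\end{proof}

For example, take $n=3$ and $(a,b,\ell)=(2,3,1)$. The fixed set of $C_6$ in $X$ is the curve $x(1+xy)=0$, so $Y$ has three orbits with stabilizer $C_6$, while $S(V)$ has one. The two values of $\eps$ are $97$ and $49$.

\section{From circle actions to contact ball bundles}\label{sec:contact}

Let $\Delta$ be the closed unit ball in standard contact $\R^d$, and let $K$ be the group of contactomorphisms supported in its interior. The complement of a point in the standard $S^d$ is contactomorphic to $\R^d$, so we regard $K$ as a subgroup of $\Cont(S^d)$. By a \textit{Darboux ball} we mean a coorientation-preserving contact embedding of $\Delta$.

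We use the contact disk theorem \cite[Section~2.6]{Ge}: any two Darboux balls in a connected contact manifold are related by a compactly supported contact isotopy. The same holds for two ordered collections of equally many disjoint balls, since they can first be shrunk by contact dilations.

\begin{lemma}\label{lem:reduce}
Let $E\to B$ be a bundle with structure group $\Cont(S^d)$, where $B$ is compact and homotopy equivalent to a finite $4$-complex. Suppose that the bundle $\xi$ of contact planes has $c_1=c_2=0$ along some section. Then the structure group reduces to $K$.
\end{lemma}

\begin{proof}
A complex vector bundle over a $4$-complex with $c_1=c_2=0$ is trivial. So $\xi$ has a unitary frame along the section, and the Darboux theorem with parameters gives a continuous family of Darboux balls in the fibers. By the disk theorem and contact isotopy extension, the structure group reduces to the pointwise stabilizer of any chosen Darboux ball in $S^d$. Choose a small ball about the point at infinity. Its stabilizer is supported in a fixed compact subset of $\R^d$, so it is conjugate into $K$.
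\end{proof}

A Weinstein cobordism of dimension $2n$ is \textit{flexible} if its handles of index $n$ are attached along loose Legendrian links. This includes the case when there are no such handles. Finite covers of flexible cobordisms are flexible, because loose charts lift.

\begin{theorem}[Cieliebak--Eliashberg {\cite[Chapters 13 and 14]{CE}}; see also \cite{Co}]\label{thm:CE}
Let $W$ be a compact $h$-cobordism of dimension $2n\geq6$.
\begin{enumerate}
\item[(i)] Given a contact structure on one end of $W$, there is a flexible Weinstein structure on $W$ having that contact manifold as its negative end.
\item[(ii)] If $W$ is diffeomorphic to a product, then the two ends of any flexible Weinstein structure on $W$ are contactomorphic.
\end{enumerate}
\end{theorem}

For a prime $p\geq7$, let $L$ be the lens space $S^5/C_p$ with a small open ball about a real point removed. Take another real point as basepoint. Then $L$ is homotopy equivalent to a $4$-complex, and complex conjugation is a based involution $\iota$ of $L$ which inverts $\pi_1(L)$. We also write $u$ for its pullback along the projection $L\to\CP^2$. The group $H^4(L;\Z)\cong\Z/p$ is generated by $u^2$. The algebra $H^*(L;\F_p)$ has basis $1,v,u,vu,u^2$, where $v$ has degree $1$, and $\iota$ changes the signs of $v$ and $u$.

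\begin{proposition}\label{prop:family}
Let $p\geq7$ be a prime with $p\equiv1\pmod n$. There are a based map $f\colon L\to BK$ and a smooth $S^d$-bundle $E\to\CP^2$ such that
\begin{enumerate}
\item[(i)] the smooth $S^d$-bundle determined by $f$ is the pullback of $E$, and
\item[(ii)] $\tau(E)=\kappa\,m\,u^2$ for an integer $m$ not divisible by $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textsl{Step 1: Choose the weights.} Let $\zeta\in\F_p$ be a primitive $n$th root of unity. Choose $r\in\F_p^\times$ with $r^2\neq1$ and $r^2\zeta^2\neq1$. By the Chinese Remainder Theorem there are relatively prime $a,b\geq2$ with $a\equiv r$ and $b\equiv r\zeta$ mod~$p$. Then choose $\ell$ and $w_4,\dots,w_n$ so that $w_i\equiv r\zeta^{i-1}$ for every $i$. Since $n\geq3$, the first two elementary symmetric functions of the $w_i$ vanish mod~$p$, and hence so does $\sum w_i^2$. By Proposition~\ref{prop:torsionY}, $E=E(Y)$ satisfies (ii).

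\smallskip
\textsl{Step 2: Make $C_p$ act by contactomorphisms.} All the weights are prime to $p$, so $C_p$ acts freely on $W$, and $W/C_p$ is an $h$-cobordism. By Theorem~\ref{thm:CE}(i), it has a flexible Weinstein structure whose negative end is the lens space $S(V)/C_p$ with its standard contact structure. Lift this structure to $W$. It induces a $C_p$-invariant contact structure $\xi$ on $Y$. Since $W$ is a product, Theorem~\ref{thm:CE}(ii) shows that $(Y,\xi)$ is the standard contact sphere. The pullback of $E$ to $L$ is $\widetilde L\times_{C_p}Y$, so it now has structure group $\Cont(S^d)$.

\smallskip
\textsl{Step 3: Reduce the structure group.} The bundle has a section, because $Y$ is $4$-connected. Give $TW$ a $C_p$-invariant complex structure compatible with the Weinstein structure. It restricts to $\xi\oplus\C$ on $Y$, and to the product bundle with fiber $V$ on $S(V)$. The section can be deformed within $\widetilde L\times_{C_p}W$ into $\widetilde L\times_{C_p}S(V)$. So along the section, $\xi$ has total Chern class $\prod(1+w_iu)$, up to the sign of $u$. By Step~1, $c_1=c_2=0$, and Lemma~\ref{lem:reduce} gives $f$.
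\end{proof}

\section{Torsion modulo $p$}\label{sec:modp}

Let $\D$ be the identity component of the group of diffeomorphisms supported in the interior of $\Delta$. For a closed oriented $d$-manifold $M$, property (T4) makes $\tau$ a homomorphism $H_4(B\diff(M))\to\Lambda$. Choose a class
\[t_M\in H^4(B\diff(M);\Lambda)\]
that induces it. Write $t_S$ for the class chosen for $S^d$, and also for its pullback to $B\D$.

\begin{lemma}\label{lem:local}
Let $j\colon(B\D)^k\to B\diff(M)$ be induced by $k$ disjoint orientation-preserving embeddings of $\Delta$ in $M$. Then $j^*t_M$ and $\sum_i\operatorname{pr}_i^*t_S$ take the same values on $H_4((B\D)^k)$.
\end{lemma}

\begin{proof}
Consider the $M$-bundle obtained by inserting ball bundles $E_1,\dots,E_k$. The complement of the balls is a trivial bundle, so by (T1) the torsion is $\sum\frac12\tau(DE_i)$. The same formula for $S^d$ and one ball shows that $\frac12\tau(DE_i)$ is the torsion of the sphere bundle determined by $E_i$.
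\end{proof}

This is a statement about real cohomology, while $H^4(L)$ is torsion. The next proposition deals with the difference.

\begin{proposition}\label{prop:modp}
Let $f$ be as in Proposition~\ref{prop:family}, and assume that $p$ does not divide the numerator of $\kappa$. Then the underlying smooth ball bundle is classified by a based map $\bar f\colon L\to B\D$. For any two disjoint balls in $M$, the map
\[g=j\circ(\bar f,\bar f\circ\iota)\colon L\to B\diff(M)\]
has $g^*t_M\neq0$ in $H^4(L;\Lambda)=\Z/p$.
\end{proposition}

\begin{proof}
Recall that $\Diff_+(S^d)$ is weakly equivalent, by multiplication, to the product of $\SO(d+1)$ and the group of diffeomorphisms supported in $\Delta$. The sphere bundle determined by $f$ comes from $\CP^2$, so its monodromy is isotopic to the identity. The same is then true of the ball bundle, and this gives $\bar f$.

There is a fibration
\[\SO(d+1)\to B\D\to B\diff(S^d),\]
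and the product decomposition shows that the inclusion of the fiber is null-homotopic. With coefficients in $\Lambda$, the fiber has $H_1=H_2=0$. So in the Serre spectral sequence the kernel of $H_3(B\D;\Lambda)\to H_3(B\diff(S^d);\Lambda)$ is the image of $H_3$ of the fiber, which is zero. The map $L\to B\diff(S^d)$ factors through $\CP^2$. It follows that $\bar f$ induces zero on $H_3(-;\Lambda)$. Since $B\D$ is simply connected, the K\"unneth formula gives the same conclusion for $(\bar f,\bar f\circ\iota)$.

By Lemma~\ref{lem:local}, the class $j^*t_M-\operatorname{pr}_1^*t_S-\operatorname{pr}_2^*t_S$ lies in the subgroup $\Ext_\Lambda(H_3((B\D)^2;\Lambda),\Lambda)$ of $H^4$. By naturality of the universal coefficient sequence, its pullback to $L$ is zero. The cohomology of $\CP^2$ is torsion-free, so Proposition~\ref{prop:family} gives $\bar f^*t_S=\kappa m u^2$. Since $\iota$ fixes $u^2$, we conclude that $g^*t_M=2\kappa m u^2\neq0$.
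\end{proof}

\section{Completion of the proof}\label{sec:last}

We first record a form of Borel's theorem that needs no finite generation hypothesis.

\begin{lemma}\label{lem:borel}
Let $G$ be a path-connected topological group, and let $p>N+1$ be an odd prime. If $H_i(G;\F_p)=0$ for all $i>N$, then $H^*(BG;\F_p)$ is a polynomial algebra on finitely many generators of even degree at most $N+1$.
\end{lemma}

\begin{proof}
The Hopf algebra $H_*(G;\F_p)$ is connected and of bounded degree, so it is a directed union of finite-dimensional Hopf subalgebras. By Borel's structure theorem \cite[Theorem~7.11]{MM}, the dual of each is a tensor product of exterior algebras on odd generators and truncated polynomial algebras of height at least $p$ on even generators. A truncated factor would be nonzero in degree at least $2(p-1)>N$, so there are none. There are at most $N$ exterior factors. Thus each subalgebra has dimension at most $2^N$, and one of them is the whole of $H_*(G;\F_p)$. So $H^*(G;\F_p)$ is exterior on odd generators of degree at most $N$, and Borel's transgression theorem \cite{Bo1} gives the result.
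\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $H_i(\cont(M);\F_p)=0$ for all $i>N$ and all $p$. By Dirichlet's theorem, choose a prime $p\equiv1\pmod n$ with $p\geq7$ and $p>N+1$ that does not divide the numerator of $\kappa$. By Lemma~\ref{lem:borel},
\[H=H^*(B\cont(M);\F_p)=\F_p[y_1,\dots,y_s],\qquad \deg y_i\leq N+1.\]
Let $t\in H^4$ be the reduction of the pullback of $t_M$.

\smallskip
\textsl{Step 1: Implant many copies of the family.} Put $k=p-1$. Choose $2k$ disjoint Darboux balls in one Darboux chart of $M$. They define a homomorphism $\mu\colon K^{2k}\to\Cont(M)$. By the disk theorem, permuting the factors changes $\mu$ by conjugation by an element of $\cont(M)$, and so does not change the based homotopy class of $B\mu$.

Take $f$ from Proposition~\ref{prop:family}, and consider the map $L^k\to B\Cont(M)$ given by
\[(q_1,\dots,q_k)\mapsto B\mu\big(f(q_1),f(\iota q_1),\dots,f(q_k),f(\iota q_k)\big).\]
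All the balls induce the same homomorphism $\pi_0(K)\to\pi_0(\Cont(M))$, and $\iota$ inverts $\pi_1(L)$. So this map is trivial on fundamental groups, and has a unique based lift
\[F\colon L^k\to B\cont(M).\]
Permuting the factors of $L^k$, or applying $\iota$ to one of them, only permutes the $2k$ arguments of $B\mu$. Hence these operations do not change the homotopy class of $F$.

\smallskip
\textsl{Step 2: Examine the induced map on cohomology.} Let $\Phi$ be $F^*$ followed by the quotient map
\[H^*(L^k;\F_p)\to\F_p[u_1,\dots,u_k]/(u_1^3,\dots,u_k^3)\]
that kills the classes of degree $1$. By Step~1, the image of $\Phi$ is fixed by all permutations and sign changes of the $u_i$. It therefore lies in the span of the elementary symmetric polynomials $e_i$ in $u_1^2,\dots,u_k^2$. Put $\sigma=e_1$. Then $\sigma^i=i!\,e_i$, and since $k=p-1$ this span is $\F_p[\sigma]/(\sigma^p)$. So we have a graded homomorphism
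\[\Phi\colon H\to\F_p[\sigma]/(\sigma^p),\qquad\deg\sigma=4.\]

The restriction of $F$ to the first factor, followed by the map to $B\diff(M)$, is the map $g$ of Proposition~\ref{prop:modp}. Hence $\Phi(t)\neq0$. The Steenrod operation $P^1$ has degree $2p-2>4$, so it vanishes on $H^*(L;\F_p)$. Being a derivation, it also vanishes on $H^*(L^k;\F_p)$. Hence $\Phi\circ P^1=0$.

\smallskip
\textsl{Step 3: Obtain the contradiction.} Since $H$ is a polynomial algebra, $\Phi$ lifts to a graded homomorphism $\Psi\colon H\to\F_p[\sigma]$. The two agree in degrees less than $4p$. Each $P^1y_i$ has degree at most $N+2p-1<4p$, so $\Psi(P^1y_i)=0$. Because $P^1$ is a derivation, it follows that $\Psi\circ P^1=0$ on all of $H$. But $t$ has degree $4$, so
\[2t^p=2P^2t=P^1(P^1t).\]
Therefore $\Psi(t)^p=0$. As $\F_p[\sigma]$ is a domain, $\Psi(t)=0$, which contradicts $\Phi(t)\neq0$.
\end{proof}

All the contactomorphisms in this argument are supported in one Darboux chart. So the same proof applies to the compactly supported contactomorphisms of any nonempty open subset of $M$, and in particular to those of standard $\R^{2n-1}$.

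\section{An element of infinite order}\label{sec:pi3}

When $n\geq4$, the extra weights allow us to make $c_1$ vanish integrally, and there is no need to pass to $C_p$.

\begin{proof}[Proof of Theorem~\ref{thm:pi3}]
Take $(a,b,\ell)=(2,3,1)$, and choose nonzero $w_4,\dots,w_n$ with sum $1$. Then $\sum w_i=0$. Give $Y$ the contact structure $\xi$ of complex tangencies, which is invariant under the whole circle.

Perturb the squared distance on $X$ to a strictly plurisubharmonic Morse function, and add the squared distance on $\C^{n-3}$. The critical points of the sum have index at most $3<n$. So by Gray stability and Theorem~\ref{thm:CE}(ii), $(Y,\xi)$ is the standard sphere. Thus $E(Y)$ has structure group $\Cont(S^d)$. It has a section, and since $X'$ is contractible, $\xi\oplus\C$ along the section is the bundle associated to $V$. This bundle has $c_1=0$ and $p_1=-2c_2=(\sum w_i^2)u^2$.

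We correct $c_2$ by a linear bundle. Let $V'$ be the complex vector bundle of rank $n$ over $S^4$ with the opposite value of $c_2$. The classes $\tau$ and $\kappa p_1$ in $H^4(B\U(n);\R)$ agree on every circle with nonzero weights, by the first calculation in Proposition~\ref{prop:torsionY}, so they are equal. Hence the torsion of $S(V')$ evaluates on $S^4$ to $-\kappa\sum w_i^2$.

Pull back $E(Y)\vee S(V')$ along the pinch map $\CP^2\to\CP^2\vee S^4$. The resulting contact sphere bundle has $c_1=c_2=0$ along a section. By Proposition~\ref{prop:torsionY}, its torsion is $2\kappa(a^2-1)(b^2-1)u^2=48\kappa u^2$. By Lemma~\ref{lem:reduce}, it is classified by a map $\CP^2\to BK_0$, where $K_0$ is the identity component of $K$. So $\tau$ is nonzero on $H_4(BK_0;\Q)$.

Two small disjoint Darboux balls in $\Delta$ make $BK_0$ a simply connected $H$-space. Its fourth rational homology is therefore spanned by spherical classes and by products of two classes of degree $2$ \cite[Appendix]{MM}. By Lemma~\ref{lem:local}, $\tau$ vanishes on the products. So it is nonzero on some element of $\pi_4(BK_0)=\pi_3(K)$. Implant this element in a Darboux ball of $M$. By Lemma~\ref{lem:local}, $t_M$ is nonzero on its image in $\pi_4(B\diff(M))$, so that image has infinite order.
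\end{proof}

\end{document}
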